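\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[text={6.7in,9.2in},centering]{geometry}

\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\map}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\wb}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
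\newcommand{\sY}{\mathscr{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Foliations with trivial canonical class on K\"ahler spaces]{Foliations with numerically trivial canonical class on normal K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe foliations with canonical singularities and numerically trivial canonical class on normal compact K\"ahler spaces, with no restriction on the singularities of the space or on the codimension. After a quasi-\'etale cover, such a foliation is the product of a variety with trivial canonical class and of a foliation which, on a resolution, is an extension of a hermitian flat bundle by a trivial one. In codimension one, this extends the classification of Druel and Ou from projective klt varieties to all normal compact K\"ahler spaces.
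\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

A compact K\"ahler manifold with vanishing first Chern class is covered by a product of a torus, Calabi-Yau manifolds and holomorphic symplectic manifolds. This decomposition also holds for klt spaces, projective (\cite{Dru18}, \cite{HP19}) or K\"ahler (\cite{BGL22}). One would like a similar statement in which the tangent sheaf is replaced by a foliation.

\medskip

In codimension one, Touzet classified the regular foliations with numerically trivial canonical class on compact K\"ahler manifolds (\cite{Tou08}). Foliations with canonical singularities were treated by Loray, Pereira and Touzet on projective manifolds (\cite{LPT18}), by Druel on projective varieties with canonical singularities (\cite{Dru21}), and by Druel and Ou on projective klt varieties (\cite[Theorem 1.1]{DO19}). These three papers rely on reduction modulo $p$. In higher codimension, Druel, Pereira, Pym and Touzet described regular numerically flat foliations on compact K\"ahler manifolds, as well as regular foliations of rank two with numerically trivial canonical class on projective manifolds (\cite{DPPT24}). Cascini and Spicer proved that a numerically trivial canonical class is torsion for log canonical foliations of rank one on $\Q$-factorial projective klt varieties (\cite{CS25}) and of corank one on projective threefolds (\cite{CS21}).

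Our main result removes three hypotheses from the theorem of Druel and Ou: projectivity, the klt condition, and the restriction on the codimension. It also applies when $K_\sG$ is not known to be $\Q$-Cartier. A foliation is called \emph{uniruled} if a general point lies on a rational curve tangent to it.

\begin{thm}\label{thm:main}
Let $(X,\omega)$ be a normal compact K\"ahler space of dimension $n$, and let $\sG$ be a foliation on $X$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $\sG$ has canonical singularities and $K_\sG\equiv 0$.
\item[(b)] $\sG$ is not uniruled and $K_\sG\cdot\omega^{n-1}\le 0$.
\end{enumerate}
If they hold, then there are normal compact K\"ahler spaces $Y$ and $Z$, a quasi-\'etale cover $f\colon Y\times Z\to X$ and a foliation $\sH$ on $Z$ whose pull-back to $Y\times Z$ is $f^{-1}\sG$, with the following properties.
\begin{enumerate}
\item $Y$ is a product, possibly empty, of irreducible Calabi-Yau and irreducible holomorphic symplectic varieties. In particular, $Y$ has canonical singularities and $K_Y\sim 0$.
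\item On a suitable resolution $M$ of $Z$, the induced foliation fits into an exact sequence
$$0\longrightarrow \fe\otimes\sO_M\longrightarrow \sH_M\overset{\eta}{\longrightarrow}\sU\longrightarrow 0,$$
where $\fe$ is an abelian Lie algebra of vector fields, $\sU$ is a hermitian flat bundle with trivial determinant, and $\eta$ is a closed holomorphic $1$-form on $M$ with values in $\sU$.
\end{enumerate}
If $X$ is klt, then $\sH$ itself is locally free and $\sH_M$ is its pull-back as a vector bundle.
\end{thm}

Taking determinants gives abundance.

\begin{cor}\label{cor:torsion}
A foliation with canonical singularities and numerically trivial canonical class on a normal compact K\"ahler space has torsion canonical class.
\end{cor}

In codimension one, the alternative of \cite{DO19} survives.

\begin{cor}\label{cor:codim1}
In Theorem \ref{thm:main}, suppose that $\sG$ has codimension one. Then $f$ can be chosen so that $\sH\cong\sO_Z^{\,\dim Z-1}$ and one of the following holds.
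\begin{enumerate}
\item $Z$ is smooth, and the leaves of $\sH$ are the orbits of a compact complex torus $G$ acting with finite stabilizers.
\item $Z$ is an equivariant compactification of a commutative complex Lie group $G$ of dimension at least $2$, and $\sH$ is induced by a Lie subgroup of codimension one.
\end{enumerate}
If $X$ is projective, then $G$ is algebraic, and in case \textup{(1)} one can take $Z=G\times C$ for a curve $C$.
\end{cor}

This simpler picture already fails in codimension two. In Example \ref{ex:nonsplit}, the general leaf is Zariski dense, $Z$ is not almost homogeneous, and the sequence in Theorem \ref{thm:main}(2) does not split. We do not treat log canonical foliations, nor the birational statement in numerical dimension zero of \cite[Corollary 1.3]{DO19}.

\medskip

The proof does not use $p$-th powers. Its main ingredients are a crepant klt modification (Proposition \ref{prop:klt}) and a positivity theorem for foliations without algebraic part (Theorem \ref{thm:positivity}). The latter builds on the algebraicity criteria of Bost, Bogomolov-McQuillan and Campana-P\u{a}un (see \cite{Bos01}, \cite{CP19}), and above all on their K\"ahler version due to Ou (\cite{Ou25}).

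\subsection*{Structure of the paper}
Section 2 collects definitions and known results. Section 3 reduces the problem to klt spaces. Section 4 deals with the transcendental part of a foliation, and Section 5 splits off the factor $Y$ from its algebraic part. The remaining factor is described in Section 6. The statements above are proved in Section 7.

\subsection*{Global conventions}
Complex spaces are reduced and irreducible, and resolutions are projective. An open set is \emph{big} if its complement lies in an analytic subset of codimension at least two. A plurisubharmonic (psh) function on a big open subset of a normal compact space is constant. We normalize $dd^c$ by $dd^c\log|z|^2=\delta_0$. An $\alpha$-psh function $\phi$ has \emph{analytic singularities} if, on some modification, $\alpha+dd^c\phi$ is the sum of an effective $\R$-divisor and a smooth semipositive form. We write $\wt q(Y)=0$ if every quasi-\'etale cover of $Y$ has a resolution with $b_1=0$.

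\section{Foliations}

This section fixes the terminology and records the results used repeatedly below.

\subsection{Definitions}
A \emph{foliation} on a normal space $X$ is a saturated coherent subsheaf $\sG\subseteq T_X$ stable under the Lie bracket. Its canonical class is $K_\sG=(\det\sG)^*$, written additively. Its pull-back under a dominant map $f\colon X'\map X$ is denoted by $f^{-1}\sG$ or $\sG_{X'}$. It has \emph{canonical singularities} if $K_\sG$ is $\Q$-Cartier and the exceptional divisor $K_{\sG_M}-\pi^*K_\sG$ is effective for every resolution $\pi\colon M\to X$. We write $K_\sG\equiv0$ if $c_1(\pi^*K_\sG)=0$ in $H^2(M,\R)$. For any $\sG$ we set $K_\sG\cdot\omega^{n-1}:=K_{\sG_M}\cdot\pi^*\omega^{n-1}$.

A subvariety is \emph{tangent} to $\sG$ if a dense open part of it lies in a leaf. Non-uniruledness passes to subfoliations and to pull-backs by generically finite maps.

\begin{thm}[{\cite[Theorems 1.1 and 1.4]{Ou25}, \cite[Theorem 5.1]{CaP25}}]\label{thm:psef}
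If $\sG$ is a non-uniruled foliation on a compact K\"ahler manifold $M$, then $K_\sG$ is pseudo-effective. This includes the case $\sG=T_M$.
\end{thm}

\subsection{The algebraic part}\label{ss:algebraic}
A foliation is \emph{purely transcendental} if no compact subvariety of positive dimension tangent to it passes through a very general point. Let $\sG$ be a foliation on a normal compact K\"ahler space $X$. Then $\sG=q^{-1}\sF$, where $q\colon X\map B$ is a meromorphic fibration onto a compact K\"ahler manifold and $\sF$ is purely transcendental.

Indeed, the argument from the projective case applies, because the cycle space of $X$ has countably many components, all compact and bimeromorphic to K\"ahler manifolds (\cite{Fuj82}). Let $F$ be a general member of a covering family of subvarieties tangent to $\sG$, of maximal dimension. In any covering family tangent to $\sG$, the members through general points of $F$ sweep out subvarieties tangent to $\sG$, so they lie in $F$. Hence the $F$ are the fibers of a map $q$ as required.

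We call $\sA:=\ker dq$ the \emph{algebraic part} of $\sG$, and $\sG$ \emph{algebraically integrable} if $\sA=\sG$. By flattening, we always choose $B$ so that every prime divisor of $X$ dominates $B$ or a divisor of $B$.

\begin{lemma}\label{lem:a_implies_b}
In Theorem \ref{thm:main}, \textup{(a)} implies \textup{(b)}.
\end{lemma}

\begin{proof}
Let $M$ be a resolution on which $q$ is holomorphic, and let $F$ be a general fiber. Then $K_F=K_{\sG_M}|_F$ is numerically equivalent to an effective $\Q$-divisor, so $F$ is not uniruled. A rational curve tangent to $\sG$ through a very general point would lie in such a fiber.
\end{proof}

\subsection{Vector fields}
Let $M$ be a compact K\"ahler manifold. By \cite{Fuj78} and \cite{Lie78}, $\textup{Aut}^0(M)$ has a Zariski topology for which its action is meromorphic. It is an extension of a compact torus by a connected linear algebraic group $L$, whose Lie algebra consists of the vector fields killed by all holomorphic $1$-forms. Stabilizers of analytic subsets and of foliations are Zariski closed. If $M$ is a resolution of a normal space $X$, then the action descends to $X$ by Blanchard's lemma, and an algebraic subgroup of $L$ fixing $x\in X$ acts algebraically on the jets at $x$.

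\begin{lemma}\label{lem:e}
Let $\sG$ be a non-uniruled foliation on $M$, and set $\fe(\sG):=H^0(M,\sG)\cap\textup{Lie}\,L$. Then $\fe(\sG)$ contains no non-zero algebraic subalgebra. In particular, it is abelian and has no non-zero nilpotent element.
\end{lemma}

\begin{proof}
The orbits of a subgroup $\mathbb{G}_a$ or $\mathbb{G}_m$ of $L$ have rational closures. Derived subalgebras and lines spanned by nilpotent elements are algebraic.
\end{proof}

\subsection{Singular metrics and flat bundles}
A \emph{psh seminorm} on a vector bundle is a function $\|\cdot\|$ on its total space such that $\log\|\cdot\|$ is psh, not identically $-\infty$, and $\|\cdot\|^2$ is a hermitian form on almost every fiber. It is a \emph{psh norm} if this form is definite almost everywhere.

\begin{fact}[{\cite{Rau15}, \cite[proof of Theorem 5.2]{CaP17}}]\label{fact:flat}
The determinant of a psh norm is a psh norm. If the determinant has zero curvature, then the norm is smooth and flat.
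\end{fact}

We call a torsion-free sheaf \emph{quasi-flat} if it has a filtration by saturated subsheaves whose graded pieces are hermitian flat bundles on a big open set.

\begin{fact}[{\cite[Theorems 1.5 and 1.14]{GKP16}, \cite[Corollary 3.6]{Gue25}}]\label{fact:mqe}
A compact klt space has a quasi-\'etale cover $X$ which is \emph{maximally quasi-\'etale}, meaning that all its quasi-\'etale covers are \'etale. Flat bundles on big open subsets of $X$ extend to flat bundles on $X$.
\end{fact}

\begin{thm}[{\cite[Theorem A]{BGL22}}]\label{thm:BB}
A compact K\"ahler klt space with numerically trivial canonical class has a quasi-\'etale cover $T\times Y$, where $T$ is a torus and $Y$ is as in Theorem \ref{thm:main}(1). Such a $Y$ satisfies $\wt q(Y)=0$, and its quasi-\'etale covers have no non-zero vector fields.
\end{thm}

\section{A crepant klt modification}

Here we show that the hypotheses on the foliation provide a klt model of the ambient space.

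\begin{prop}\label{prop:klt}
Suppose that $(X,\sG)$ satisfies condition \textup{(b)} of Theorem \ref{thm:main}. Then $K_\sG$ is hermitian flat on $X_\textup{reg}$. Moreover, there is a projective bimeromorphic morphism $X'\to X$ such that $X'$ is klt, $K_{\sG_{X'}}$ is hermitian flat on $X'_\textup{reg}$, and all exceptional divisors are invariant under $\sG_{X'}$.
\end{prop}

\begin{proof}
Let $\pi\colon M\to X$ be a log resolution which is an isomorphism over $X_\textup{reg}$, with reduced exceptional divisor $E$. Choose $A\ge 0$ with support $E$ such that $-A$ is $\pi$-ample. By Theorem \ref{thm:psef}, $K_{\sG_M}$ has a singular metric with curvature current $N\ge0$. Since $N\cdot\pi^*\omega^{n-1}\le0$, this current is an effective $\R$-divisor supported on $E$. This proves the first assertion.

\medskip
\noindent\textit{Step 1.} Run the $(K_M+E)$-MMP over $X$ with scaling of $-A$. While the scaling parameter exceeds a given small rational $t>0$, this is an MMP with scaling for the klt pair $(M,E-tA)$. For a projective bimeromorphic morphism of compact spaces, such an MMP exists and terminates (\cite[Theorem 1.4]{DHP24}). So the program either stops or has parameters tending to $0$.

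Only finitely many steps contract a divisor. Let $X'$ be a model reached after all of them, and denote strict transforms by primes. Then $(X',E')$ is $\Q$-factorial and dlt, so $X'$ is klt. For arbitrarily small $t$, the divisor $K_{X'}+E'-tA'$ becomes nef over $X$ on a small modification of $X'$.

Let $E_0$ be a component of $E'$, and let $G$ be a connected component of a very general fiber of $E_0$ over its image in $X$. Adjunction gives a projective log canonical pair $(G,\Delta_G)$ with $K_G+\Delta_G=(K_{X'}+E')|_G$. This divisor is pseudo-effective by the previous paragraph.

\medskip
\noindent\textit{Step 2.} Let $E'_\textup{ni}$ be the sum of the non-invariant components of $E'$. Fix a relatively ample divisor $H$ on $X'$, and let $C\subseteq G$ be a general complete intersection curve for $H$. We claim that
\begin{equation}\label{eq:nef}
(K_{\sG_{X'}}+E'_\textup{ni})\cdot C\ge0.
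\end{equation}
Along a big open subset of $G$, the pair $(X',E')$ is locally either log smooth, or the quotient of $(\C^n,\{x_1=0\})$ by a cyclic group acting with weights $\frac1m(1,a,0,\dots,0)$, where $\gcd(a,m)=1$. In the second case the coefficient of $\Delta_G$ is $1-\frac1m$. An adapted cover $\gamma\colon\wt G\to G$ of $(G,\Delta_G)$ lifts locally to these charts. So the bundles $\Omega^1(\log E')$ on the charts pull back to a vector bundle $\sW$ on a big open subset of $\wt G$.

The residue sequence along $E_0$ and the conormal sequence of $G$ in $E_0$ give a filtration of $\sW$. Its graded pieces are trivial bundles and the orbifold cotangent bundle of $(G,\Delta_G)$. By \cite[Theorem 2.1]{CP15}, the latter has minimal slope $\ge0$ with respect to $\gamma^*H$, because $(G,\Delta_G)$ is log canonical and $K_G+\Delta_G$ is pseudo-effective. Hence $\wedge^r\sW$ has minimal slope $\ge0$, where $r$ is the rank of $\sG$.

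On the charts, $\sG_{X'}\cap T(-\log E')$ has determinant $-(K_{\sG_{X'}}+E'_\textup{ni})$, and it is a subbundle of $T(-\log E')$ at general points of $E_0$. So $\wedge^r\sW$ has a non-zero map to the pull-back of $K_{\sG_{X'}}+E'_\textup{ni}$. This proves \eqref{eq:nef}.

\medskip
\noindent\textit{Step 3.} The metric on $K_{\sG_M}$ induces one on $K_{\sG_{X'}}$ with curvature $N'$. Thus the effective exceptional divisor $F:=N'+E'_\textup{ni}$ satisfies $F\cdot C\ge0$ for all $E_0$ and $C$ as above.

Suppose that $F\ne0$. Work near a very general point of a component of maximal dimension of its image in $X$. Cut by general hypersurfaces from $X$ until this image is a point, and then by general members of multiples of $H$, down to a surface. On this surface $F$ becomes a non-zero effective exceptional divisor which is non-negative on each of its components. This contradicts negative definiteness. Hence $N'=E'_\textup{ni}=0$.
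\end{proof}

\section{Purely transcendental foliations}

The goal of this section is the following theorem, in which nothing is assumed about the singularities or the canonical class.

\begin{thm}\label{thm:positivity}
Let $\sF$ be a purely transcendental foliation on a compact K\"ahler manifold $(B,\omega)$. There is a filtration $\sF=\sF_0\supset\dots\supset\sF_l=0$ by saturated subsheaves such that each $(\sF_i/\sF_{i+1})\otimes\det\sF$ has a psh norm on a big open set.
\end{thm}

Fix a non-zero saturated subsheaf $\sE\subseteq\sF$. Let $B^\circ$ be the big open set where $\sE\subseteq\sF\subseteq T_B$ are subbundles, and identify it with its diagonal in $B\times B$. Let $\Lambda\subset B^\circ\times B^\circ$ be the \emph{graph} of $\sF$. This is a locally closed submanifold which, near each point of $B^\circ$, consists of the pairs of points on a common local leaf. The normal bundle of $B^\circ$ in $\Lambda$ is $\sF$. Let $\fm\subset\sO_\Lambda$ be the ideal of $B^\circ$, and set $\alpha:=\textup{pr}_1^*\omega+\textup{pr}_2^*\omega$.

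The next two lemmas are a variant of \cite[Theorem 1.2]{Ou25}, from which we take the idea of using Demailly's mass concentration.

\begin{lemma}\label{lem:mass}
Let $V$ be a compact K\"ahler manifold and let $\alpha$ be a closed $(1,1)$-form whose class contains a K\"ahler current. Let $g\ne0$ be a germ of holomorphic function vanishing at $o\in V$, and let $z$ be coordinates centered at $o$. For every $C>0$, there is an $\alpha$-psh function $\phi$ with analytic singularities such that $\phi\le C\log|z|^2+O(1)$ on $\{g=0\}$.
\end{lemma}

\begin{proof}
Choose $\phi_0$ and a K\"ahler form $\kappa$ with $\alpha+dd^c\phi_0\ge2\kappa$. Set $N:=\dim V$. We may assume that $(g,z_2,\dots,z_N)$ is a finite map germ, of degree $e$. Set
$$u:=\tfrac{2C}{k}\log\big(|g|^2+|z_2|^{2k}+\dots+|z_N|^{2k}\big).$$
Then $(dd^cu)^N=\frac{e(2C)^N}{k}\delta_o$. Fix $k$ so large that this mass is less than $\int\kappa^N$.

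We argue as in \cite[Section 6]{Dem93}. Let $u_s$ be a regularized maximum of $u$ and $-s$. For large $s$, the smooth measure $(dd^cu_s)^N$ has compact support near $o$ and the same mass. By Yau's theorem we can solve $(\kappa+dd^c\psi_s)^N=(dd^cu_s)^N+c\,\kappa^N$ with $c>0$ and $\sup\psi_s=0$. The comparison principle on a fixed ball gives $\psi_s\le u_s+O(1)$, uniformly in $s$. A limit $\psi$ is $\kappa$-psh and satisfies $\psi\le u+O(1)$.

By \cite{Dem92}, for large $m$ there is an $\alpha$-psh function $\phi$ with analytic singularities described by the $m$-th root of the multiplier ideal of $m(\phi_0+\psi)$. By Skoda's theorem, this ideal lies in $(g,z_2^k,\dots,z_N^k)^{\lfloor 2Cm/k\rfloor-N}$ at $o$. So $\phi\le u/2+O(1)$ for large $m$.
\end{proof}

\begin{lemma}\label{lem:lelong}
Let $\Sigma\not\subseteq B^\circ$ be an irreducible locally closed analytic subset of $\Lambda$ containing a non-empty open subset $U$ of $B^\circ$. Let $V$ be a resolution of its Zariski closure $\wb\Sigma\subseteq B\times B$. For every $C>0$, there is an $\alpha$-psh function $\phi$ on $V$ with analytic singularities such that $\phi\le C\log|\fm|^2+O(1)$ on $\Sigma$ near a general point of $U$.
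\end{lemma}

The inequality is understood on the dense subset of $\Sigma$ over which $V\to\wb\Sigma$ is an isomorphism.

\begin{proof}
No non-empty open subset of $\wb\Sigma$ lies in $\Lambda$. Otherwise the general fibers of $\textup{pr}_1\colon\wb\Sigma\to B$, which have positive dimension and cover $B$, would be tangent to $\sF$.

We may replace $\Sigma$ by an irreducible component of $\wb\Sigma\cap\Lambda$ containing it, so that $B^\circ\subset\Sigma$. On the normalized blow-up of $\fm$ in $\Sigma$, finitely many exceptional prime divisors $E$ dominate $B^\circ$. By normality, and since we can average functions, it suffices to find for each such $E$ a function $\phi$ with arbitrarily large Lelong number along $E$. Let $\Sigma'$ be a resolution of the blow-up on which $h\colon\Sigma'\to V$ is holomorphic and the strict transform of $E$, still denoted by $E$, is smooth.

Let $\phi$ be any $\alpha$-psh function with analytic singularities. Then $h^*\phi\not\equiv-\infty$ by Zariski density. Let $\nu$ be its Lelong number along $E$. The current $\alpha+dd^ch^*\phi-\nu[E]$ restricts to a closed positive current $T$ on $E$, in the class $(\alpha-\nu E)|_E$. For $y\in E$ we have $\nu(T,y)\ge\nu(h^*\phi,y)-\nu$.

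We claim that there are $y\in E$ and $c>0$, independent of $\phi$, with $\nu(T,y)\le c(1+\nu)$. There is a natural map $j\colon E\to P$ to the bundle $P$ of lines in $T_B$. It is proper over $B^\circ$ and generically finite onto its image. Let $\textup{Gr}\to B$ be the bundle of linear subspaces of codimension $\dim E-\dim B$ in the fibers of $P$, and let $\textup{Gr}^\circ$ be its restriction to $B^\circ$. The incidence space
$$I:=\{(y,\Pi)\in E\times_B\textup{Gr}\mid j(y)\in\Pi\}$$
is a Grassmann bundle over $E$, and $I\to\textup{Gr}^\circ$ is proper, surjective and generically finite. Choose $(y,\Pi)$ where this map is \'etale.

Pull $T$ back to $I$ and push it forward to $\textup{Gr}^\circ$. The result is a closed positive $(1,1)$-current with Lelong number at least $\nu(T,y)$ at $\Pi$. Since $\textup{Gr}^\circ$ is big in the compact K\"ahler manifold $\textup{Gr}$, this current extends to $\textup{Gr}$. Its class in $H^2(\textup{Gr},\R)=H^2(\textup{Gr}^\circ,\R)$ is an affine function of $\nu$. Lelong numbers are bounded by a constant times the mass, and the claim follows.

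Therefore $\nu(h^*\phi,y)\le\nu+c(1+\nu)$. By the first paragraph, some local equation of $\Lambda$ pulls back to a non-zero germ $g$ at $h(y)\in V$, and $g\circ h=0$. Lemma \ref{lem:mass} makes $\nu(h^*\phi,y)$, and hence $\nu$, as large as we wish.
\end{proof}

We now cut down the centers of these singularities, following the method of Kawamata-Shokurov and of Angehrn-Siu (\cite{AS95}).

\begin{lemma}\label{lem:cut}
Let $U\Subset B^\circ$ be a connected open set and let $\eps>0$. There is a non-zero hermitian seminorm on $(\sE\otimes\det\sF)|_U$ such that $\log\|\cdot\|^2$ is $2\eps\omega$-psh on the total space.
\end{lemma}

\begin{proof}
We work over a neighborhood of $\wb U$ in $\Lambda$ with connected trace on $B^\circ$. We shrink it finitely many times, passing to connected components when necessary. Define $\fm^2\subseteq\mathfrak q\subset\fm$ by $\fm/\mathfrak q=\sE^*$, and set $\sQ:=K_\Lambda\otimes\sO_\Lambda/\mathfrak q$. This is an extension of vector bundles on $B^\circ$. So a coherent subsheaf of $\sQ$ with one zero stalk on $B^\circ$ is zero.

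A \emph{datum} consists of
\begin{enumerate}
\item a connected manifold $W$ and a projective morphism $\mu$ from $W$ to our neighborhood;
\item a line bundle $L$ on $W$ with a singular metric of curvature $[\Theta]+\kappa-\eps\mu^*\alpha$, where $\kappa$ is a K\"ahler form and $\Theta$ is an $\R$-divisor with simple normal crossings and coefficients in $[0,1)$;
\item a non-zero $\sO_\Lambda$-linear map $\theta\colon\sM:=\mu_*(K_W+L)\to\sQ$.
\end{enumerate}
The identity map, with $L$ trivial, is a datum. Choose a datum with $\dim W$ minimal. Its image $\Sigma:=\mu(W)$ contains $U$.

\medskip
\noindent\textit{Step 1.} We show that $\Sigma\subseteq B^\circ$. Suppose not. By the Artin-Rees lemma for proper maps (see \cite{BS76}), there is a $k$ such that $\mu_*(\fm^k\cdot(K_W+L))\subseteq\fm^2\sM$ at one point of $U$. So $\theta$ vanishes on $\mu_*(\fm^k\cdot(K_W+L))$. Choose $\delta>0$ such that $\kappa-\delta\mu^*\alpha$ is K\"ahler, and apply Lemma \ref{lem:lelong} with $\delta C=k+\dim W$.

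Let $\rho\colon W'\to W$ be a composition of blow-ups, and set $\mu':=\mu\circ\rho$. Define $\Theta'$ by $K_{W'}+\Theta'=\rho^*(K_W+\Theta)$. We can arrange that $\fm\sO_{W'}=\sO_{W'}(-A)$, that $\delta(\alpha+dd^c\phi)$ pulls back to an effective divisor $D$ plus a smooth semipositive form, and that all divisors involved have simple normal crossings. Over a neighborhood of a general point of $U$ we have $D\ge(k+\dim W)A$.

Choose a small effective $\R$-divisor $G$ such that $\rho^*(\kappa-\delta\mu^*\alpha)-G$ is represented by a K\"ahler form and $\lfloor\Theta'+G\rfloor\le0$. We take its coefficients along the components of $D$ to be general. For $t\in[0,1]$, set
$$\Theta_t:=\Theta'+G+tD,\qquad L_t:=\rho^*(K_W+L)-K_{W'}-\lfloor\Theta_t\rfloor,\qquad\sM_t:=\mu'_*(K_{W'}+L_t)\subseteq\sM.$$
Then $L_t$ has a metric of curvature $[\{\Theta_t\}]+\kappa_t-\eps\mu'^*\alpha$, where $\kappa_t$ is a K\"ahler form representing
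$$\big(\rho^*(\kappa-\delta\mu^*\alpha)-G\big)+\big(\delta\mu'^*\alpha-tD\big).$$

We have $\sM_0=\sM$. On the other hand, $-\lfloor\Theta_1\rfloor\le K_{W'/W}-\lfloor D\rfloor$. By Skoda's theorem, $\sM_1\subseteq\mu_*(\fm^k\cdot(K_W+L))$ at a general point of $U$, so $\theta(\sM_1)=0$.

Let $t$ be minimal with $\theta(\sM_t)=0$. By the choice of $G$, the divisor $\lfloor\Theta_t\rfloor$ jumps at $t$ by a single smooth prime divisor $S$. For $t'<t$ close to $t$, we have an exact sequence
$$0\to\sM_t\to\sM_{t'}\to\mu'_*(K_S+L_t|_S)\to R^1\mu'_*(K_{W'}+L_t).$$
The last term is zero by Nadel's vanishing theorem, applied over small Stein open sets on which $\alpha$ has a potential. So $\theta$ induces a non-zero map $\mu'_*(K_S+L_t|_S)\to\sQ$. Since $S$ is not a component of $\{\Theta_t\}$, this is a datum, which contradicts minimality.

\medskip
\noindent\textit{Step 2.} Now $\fm\sM=0$. So $\theta$ takes values in the annihilator of $\fm$ in $\sQ$, which is $K_B\otimes\det\sF^*\otimes\sE^*$. We obtain a non-zero map
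$$\mu_*(K_{W/B}+L)\to(\sE\otimes\det\sF)^*.$$
By \cite{PT18} and \cite[Theorem 21.1]{HPS18}, the $L^2$ metric on such a direct image is semipositively curved whenever the metric on $L$ is semipositively curved with trivial multiplier ideal. Apply this locally on $U$, after twisting by a potential of $\eps\alpha|_U=2\eps\omega$. The dual metric pulls back to the required seminorm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positivity}]
It suffices to find a saturated subsheaf $\sE'\subsetneq\sE$ such that $(\sE/\sE')\otimes\det\sF$ has a psh norm on a big open set. Set $\sV:=(\sE\otimes\det\sF)|_{B^\circ}$.

There is a compact set $K\subset B^\circ$ such that every point of $B^\circ$ lies on a closed coordinate disc in $B^\circ$ with boundary in the interior of $K$. Indeed, through any $b_0\in B$ there is a linear disc in a chart meeting $B\setminus B^\circ$ at most in $b_0$. For $b\in B^\circ$ near $b_0$, a general nearby disc through $b$ misses $B\setminus B^\circ$, which has codimension at least two. Now use the compactness of $B$.

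Apply Lemma \ref{lem:cut} to an exhaustion $U_j$ of $B^\circ$ with $\eps_j\to0$. Scale the seminorms so that their supremum on the unit sphere bundle of a fixed smooth metric over $K$ is $1$. The bundle $\sV$ is trivial on a thin polydisc around each of the above discs. So the seminorms are locally uniformly bounded on $B^\circ$ by the maximum principle. By Hartogs' lemma, a subsequence of their logarithms converges in $L^1_\textup{loc}$ and almost everywhere to a psh function. This gives a psh seminorm $\|\cdot\|$ on $\sV$.

The locus where $\|\cdot\|^{-2\,\textup{rank}\,\sV}$ is not locally integrable is an analytic cone in $\sV$. By the theorems of Fubini and Ohsawa-Takegoshi, its fiber over almost every point is the kernel of the seminorm. So these kernels define a meromorphic section of a Grassmann bundle over $B^\circ$, which extends to $B$ by Levi's theorem. The corresponding saturated subsheaf $\sE'$ has the required property.
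\end{proof}

\begin{cor}\label{cor:quasiflat}
Let $\sG$ be a non-uniruled foliation on a normal compact K\"ahler space $X$, with algebraic part $\sA$. If $\det\sG$ is hermitian flat on $X_\textup{reg}$, then so is $\det\sA$, and $\sG/\sA$ is quasi-flat.
\end{cor}

\begin{proof}
Write $\sG=q^{-1}\sF$ as in paragraph \ref{ss:algebraic}. Let $\sQ_i$ be the graded pieces of the filtration of $\sQ:=\sG/\sA$ induced by Theorem \ref{thm:positivity}. By the choice of $B$, inverse images of big open sets are big. On a big open set, $dq$ gives generic isomorphisms $\sQ_i\to q^*(\sF_i/\sF_{i+1})$. So each $\sQ_i\otimes\det\sQ$ has a psh norm $h_i$ there.

The product of the $\det h_i$ is a psh norm on $(\det\sQ)^{1+\textup{rank}\,\sQ}$. Let $h$ be its root on $\det\sQ$. By Theorem \ref{thm:psef}, $\det\sA$ also has a psh norm $h'$. The logarithm of the ratio of $hh'$ to the flat metric on $\det\sG$ is psh, hence constant. So $h$, $h'$ and all the $\det h_i$ have zero curvature. We conclude by Fact \ref{fact:flat}.
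\end{proof}

\section{Algebraically integrable foliations}

In this section we split off the factor $Y$. For projective varieties, compare \cite[Theorem 1.5]{Dru21}. In the K\"ahler setting the torus part of the leaves need not split off, so we leave it in the second factor.

\begin{prop}\label{prop:split}
Let $(X,\omega)$ be a compact K\"ahler klt space. Let $\sA$ be a non-uniruled algebraically integrable foliation whose determinant is hermitian flat on $X_\textup{reg}$. There is a quasi-\'etale cover $Y\times Z\to X$, with $Y$ as in Theorem \ref{thm:main}(1), on which $\sA$ becomes the pull-back of a foliation on $Z$ that is hermitian flat on $Z_\textup{reg}$.
\end{prop}

We need an analogue of \cite[Lemma 4.6]{Dru18}.

\begin{lemma}\label{lem:stein}
Let $g\colon Y'\times Z'\to X$ be a morphism of normal compact K\"ahler spaces, with $H^1(Y',\R)=0$. The Stein factorization of $g$ is the product of those of $g(\cdot,z_0)$ and $g(y_0,\cdot)$.
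\end{lemma}

\begin{proof}
By the K\"unneth formula, $g^*\omega$ is cohomologous to the sum of the semipositive forms $g(\cdot,z_0)^*\omega$ and $g(y_0,\cdot)^*\omega$. So a subvariety is mapped to a point by $g$ if and only if its two projections are mapped to points by $g(\cdot,z_0)$ and $g(y_0,\cdot)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
We may assume that $X$ is maximally quasi-\'etale, so that $\sL:=\det\sA$ is a hermitian flat line bundle. Let $p$ be the rank of $\sA$, and let $v\colon\Omega_X^p\to\sL^{-1}$ be the $p$-vector defining it. Let $U$ be the normalized graph of $q\colon X\map B$, and let $F$ be a very general fiber of $U\to B$, with resolution $\wt F$. Then $F$ is normal, and $F\to X$ is finite and generically injective.

\medskip
\noindent\textit{Step 1. The leaves.} The restriction of $v$ to $F_\textup{reg}$ is holomorphic, as in \cite[Proposition 4.5]{ADK08}. Indeed, at a general point of a divisor of $F$, choose coordinates $t,f_2,\dots,f_p$ with the $f_i$ coming from $X$. The derivation $f\mapsto v(df\wedge df_2\wedge\dots\wedge df_p)$ of the image of $F$ lifts to the normalization $F$ by Seidenberg's theorem.

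By Theorem \ref{thm:psef}, $K_{\wt F}^{-1}$ has a psh norm. Then $\log\|v\|$ is psh on $F_\textup{reg}$, hence constant. So $v$ has no zeros on $F_\textup{reg}$, and $\tau:=v^{-1}$ is a holomorphic $\sL$-valued $p$-form on $\wt F$. Thus $F$ has canonical singularities and $K_F\equiv0$.

\medskip
\noindent\textit{Step 2. A connection.} We use a construction from \cite[Section 5]{LPT18} and \cite[Section 3]{DPPT24}. The contraction $\iota_v\omega^p$ is a smooth $\bar\partial$-closed $(0,p)$-form on $X$ with values in $\sL^{-1}$. On a resolution of $U$ it is cohomologous to $\wb\sigma$, where $\sigma$ is a closed holomorphic $\sL$-valued $p$-form. The integral $\int_{\wt F}\tau\wedge\wb\sigma$ is a non-zero multiple of $\int_F\omega^p$. So the constant function $\sigma(v)$ is non-zero, and we normalize it to be $1$.

Up to sign, the map $w\mapsto\iota_{(\iota_w\sigma)}v$ is a retraction of $T_X$ onto $\sA$. Let $\sB$ be its kernel, so that $T_X=\sA\oplus\sB$. Over a dense Zariski open set $B^*\subseteq B$, the map $U\to B$ is flat with normal fibers, and $\sigma$ has no zeros on the smooth loci of the fibers. There, the lifts to $\sB$ of local vector fields on $B^*$ are holomorphic on a big open set, hence everywhere. Their flows show that $U\to B$ is locally trivial over $B^*$.

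\medskip
\noindent\textit{Step 3. The torus part.} Let $T\times Y\to F$ be given by Theorem \ref{thm:BB}. On $T\times Y$ and on its quasi-\'etale covers, the summand $T_T$ is spanned by the global vector fields, and $T_Y$ is the common kernel of the global $1$-forms. So the decomposition descends to $F_\textup{reg}$. So does the metric on $T_T$ given by the translation invariant form cohomologous to $\omega|_T$. The flows of Step 2 preserve these data. We obtain a decomposition $\sA=\sY\oplus\sT$ and a flat metric on $\sT$ on the locus where $U\to B$ is smooth over $B^*$.

A prime divisor $D\subset X$ whose general point is not in this locus does not dominate $B$, so it is invariant under $\sA$. Near a general point of $D$, the foliation $\sA$ is given by a submersion $(x_1,\dots,x_{n-p})$ with $D=\{x_1=0\}$. Away from $D$, the flow of the lift of $\partial/\partial x_1$ to $\sB$ preserves the decomposition and the metric. So both extend across $D$.

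Hence $\sA=\sY\oplus\sT$ on $X$, where $\sT$ and $\det\sY$ are hermitian flat. The foliation $\sY$ is algebraically integrable, and Step 1 applies to it. Its general normalized leaf closure is the image of $Y$ under a finite map, which is quasi-\'etale because both canonical classes are numerically trivial. Replacing $\sA$ by $\sY$, we may assume that $\wt q(F)=0$ and $H^0(F,T_F)=0$. It remains to find a quasi-\'etale cover $F\times Z\to X$ on which $\sA$ becomes $T_F$.

\medskip
\noindent\textit{Step 4. A product.} Consider the Douady space of $F\times U$ near the graph of the inclusion $F\subset U$. Since $\textup{Aut}^0(F)$ is trivial, Step 2 identifies it, as a set, with an open subset of $B$. Let $Z_1$ be a smooth compact K\"ahler model of the corresponding component (\cite{Fuj82}). Evaluation gives a generically finite dominant map $g\colon F\times Z_1\map X$ sending the two factors into $\sA$ and $\sB$.

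For $z$ in a dense Zariski open set $Z_1^*$, the maps $g_z:=g(\cdot,z)$ are pairwise distinct and identify $F$ with a fiber over $B^*$. Fix a general point $y_0\in F$. Blowing up $Z_1$, we may assume that $g(y_0,\cdot)$ is holomorphic. We claim that $g$ is then holomorphic.

Set $\omega_F:=\omega|_F$ and $\omega_Z:=g(y_0,\cdot)^*\omega$. Since $H^1(\wt F,\sO)=0$, there is a unique smooth function $\Phi$ on $\wt F\times Z_1^*$ such that
\begin{equation}\label{eq:potential}
g^*\omega=\omega_F+\omega_Z+dd^c\Phi\quad\text{and}\quad\Phi(y_0,\cdot)=0.
\end{equation}
The $\omega$-norm of $v$ is bounded on $X$. Hence
$$\big(\omega_F+dd^c\Phi(\cdot,z)\big)^p\le C\,g_z^*\big(i^{p^2}\sigma\wedge\wb\sigma\big)$$
with $C$ independent of $z$. The measures on the right are proportional to each other, since the logarithms of their ratios are pluriharmonic on $F_\textup{reg}$. They have the same mass, since $\sigma$ is closed. So they all equal one smooth measure on $\wt F$. The uniform estimate for Monge-Amp\`ere equations in a big semipositive class (\cite[Theorem 2.1]{EGZ09}) bounds the oscillation of $\Phi(\cdot,z)$ independently of $z$. Thus $\Phi$ is bounded.

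Bounded pluriharmonic functions extend across analytic subsets, so \eqref{eq:potential} holds on all of a resolution of the graph of $g$. On its fibers over $F\times Z_1$, the semipositive form $g^*\omega$ is therefore exact. Hence these fibers are mapped to points in $X$, which proves the claim.

By Lemma \ref{lem:stein}, $g$ induces a finite map $F\times Z\to X$ with $Z$ bimeromorphic to $Z_1$. Consider a general point of a prime divisor of $F\times Z$. Its image is a smooth point of $X$, near which $\sA$ and $\sB$ define a product structure. There $g$ has the form $(g_1(y),g_2(z))$. The map $g_1$ is generically injective because a general $g_z$ is. The map $g_2$ is generically injective because $g_2(z)=g_2(z')$ forces $g_z=g_{z'}$. So both are local isomorphisms, and $F\times Z\to X$ is quasi-\'etale.
\end{proof}

\section{Quasi-flat foliations}

A quasi-flat reflexive sheaf need not be locally free, and its second Chern class need not vanish. Neither defect occurs for non-uniruled foliations, up to a quasi-\'etale cover.

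\begin{prop}\label{prop:flat}
Let $\sH$ be a non-uniruled quasi-flat foliation on a compact K\"ahler klt space $Z$. After replacing $Z$ by a quasi-\'etale cover, $\sH$ is locally free, $\sH_M=\pi^*\sH$ on the functorial resolution $\pi\colon M\to Z$, and Theorem \ref{thm:main}(2) holds with $\fe=\fe(\sH_M)$.
\end{prop}

\begin{proof}
Recall that local vector fields on $Z$ lift to $M$. We assume that $Z$ is maximally quasi-\'etale, and set $\fe:=\fe(\sH_M)$.

\medskip
\noindent\textit{Step 1.} Let $(\C^n,0)\to(Z,x)$ be a quasi-\'etale quotient chart, and let $\wt\sH$ be the induced foliation. We show that an element $e\in\fe$ whose lift lies in $\fm_0\wt\sH$ is zero.

The Zariski closure of the flow of $e$ is a commutative linear algebraic group which fixes $x$ and preserves $\sH$. Let $T$ be its maximal torus, and let $e=e_s+e_n$ be the Jordan decomposition. The field $e_n$ acts nilpotently on the jets of $Z$ at $x$. Hence it acts nilpotently on $T_0\C^n$, as one sees by multiplying the Galois conjugates of an eigenform. A finite cover $K$ of the maximal compact subgroup of $T$ acts on the chart.

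Let $\wt\sH(0)\subseteq T_0\C^n$ be the space of values of $\wt\sH$. By assumption, $e$ acts as zero on $T_0\C^n/\wt\sH(0)$. So does $e_s$, and therefore $K$ acts trivially on this quotient. By averaging, we find sections $w_1,\dots,w_s$ of $\wt\sH$ which are eigenvectors for $K$ and whose values at $0$ form a basis of the sum of the non-trivial weight spaces. The map
$$\textup{Fix}(K)\times\C^s\to\C^n,\qquad(y,t)\mapsto\exp(t_1w_1)\cdots\exp(t_sw_s)(y)$$
is an isomorphism of germs. It is equivariant for a linear action of $K$ on $\C^s$, and it sends the slices $\{y\}\times\C^s$ into leaves for general $y$. So the orbits of $K$ are tangent to $\wt\sH$, and $\textup{Lie}\,T\subseteq\fe$. Lemma \ref{lem:e} shows first that $T$ is trivial, and then that $e=0$.

\medskip
\noindent\textit{Step 2.} In particular $\dim\fe\le\textup{rank}\,\sH$. So we may assume that $\dim\fe$ does not increase on \'etale covers of $Z$, or equivalently of $M$.

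There is an open set $Z^\circ$, with complement of codimension at least three, which has quotient singularities (\cite[Lemma 5.8]{GK20}) and on whose charts the reflexive sheaf $\wt\sH$ is locally free. By Step 1, $\fe\otimes\sO$ is a subbundle of $\wt\sH$. By averaging, it is locally a direct summand of $\sH$ on $Z^\circ$. So $\sH/(\fe\otimes\sO_Z)$ agrees on $Z^\circ$ with its double dual $\sQ$.

The sheaf $\sH$ is slope semistable of degree zero, and its reflexive Jordan-H\"older factors are hermitian flat bundles on $Z$. The same then holds for $\sQ$. Let $\sU\subseteq\sQ$ be its maximal polystable subsheaf of degree zero, which is a hermitian flat bundle.

The inverse image of $\sU$ in $\sH|_{Z^\circ}$ is given by a class in $H^1(Z^\circ,\sU^*\otimes\fe)$. Since $Z$ is Cohen-Macaulay, this group equals $H^1(Z,\sU^*\otimes\fe)$. We obtain a locally free subsheaf $\sV\subseteq\sH$ and an exact sequence on $Z$
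$$0\to\fe\otimes\sO\to\sV\to\sU\to0.$$
We use the same letters for the pull-backs to $M$, so that $\sV\subseteq\sH_M$.

Let $r\colon M\map R$ be the maximal rationally connected fibration, and set $m:=\dim R$. It is almost holomorphic, $R$ is not uniruled, and $\fe$ is tangent to the fibers. Near a general fiber, every holomorphic form with hermitian flat coefficients is pulled back from $R$. So it is killed by contraction with $\fe$.

In particular, a holomorphic $1$-form with values in a hermitian flat bundle $\sW$ induces a map $\sU\to\sW$, which is necessarily parallel. Let $\sU'$ be the intersection of the kernels of all these maps. It is a flat summand of $\sU$. Let $\sV'\subseteq\sV$ be its inverse image. The next two steps show that $\sU'=0$.

\medskip
\noindent\textit{Step 3.} We show that $\sV'$ is tangent to the fibers of $r$. We may assume that $m>0$. By Theorem \ref{thm:psef}, the saturation of $r^*K_R$ in $\Omega^m_M$ is a pseudo-effective line bundle. Let $\sigma$ be a local generator, and let $\phi$ be the corresponding psh weight.

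Let $(u_j)$ be a local parallel orthonormal frame of $\sU'$, and let $(e_a)$ be a basis of $\fe$. By Hodge theory, $\sV'\to\sU'$ has a smooth splitting $u_j\mapsto s_j$ with $\bar\partial s_j=\sum_a\wb\beta_{ja}e_a$, where each $\sum_j\beta_{ja}u_j$ is a global holomorphic $\sU'$-valued $1$-form.

The $(m-1)$-forms $\theta_j:=\iota_{s_j}\sigma$ do not depend on the splitting, so they are holomorphic. Demailly proved that a holomorphic form $\theta$ on a compact K\"ahler manifold, with values in the dual of a line bundle with psh weight $\phi$, satisfies $\partial(e^\phi\theta)=0$ (\cite{Dem02}). His integration by parts is unchanged in the presence of hermitian flat coefficients, as one simply sums over a parallel orthonormal frame. Hence the currents $S_j:=e^\phi\theta_j\wedge\wb\sigma$ are $\partial$-closed.

Let $\kappa$ be a K\"ahler form on $M$. Since $e_a$ is killed by holomorphic $1$-forms, $\iota_{e_a}\kappa=\bar\partial\mu_a$ for a smooth function $\mu_a$. The forms $\iota_{s_j}\kappa+\sum_a\mu_a\wb\beta_{ja}$ are the components of a $\bar\partial$-closed $(0,1)$-form with values in $\sU'^*$. Taking its Hodge decomposition and conjugating, we get
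$$\iota_{\wb s_j}\kappa=\partial\nu_j+\eta_j-\sum_a\wb\mu_a\beta_{ja},$$
where $\sum\nu_ju_j$ is a smooth section of $\sU'$ and $\sum\eta_ju_j$ is a holomorphic $1$-form.

We have $\eta_j\wedge\sigma=0$, and $\eta_j(s_j)=0$ by the definition of $\sU'$. So $\eta_j\wedge\theta_j=0$. Likewise $\beta_{ja}\wedge\theta_j=0$. Stokes' formula now gives
$$\int_M\sum_j\iota_{\wb s_j}\kappa\wedge S_j\wedge\kappa^{\dim M-m}=0.$$
Up to a non-zero constant, the integrand is $e^\phi|\sigma|^2\sum_j|s_j^\perp|^2\kappa^{\dim M}$, where $s_j^\perp$ is the component of $s_j$ orthogonal to the fibers of $r$. So $s_j^\perp=0$.

\medskip
\noindent\textit{Step 4.} Let $G$ be a very general fiber of $r$. It is a simply connected projective manifold, so $\sV'|_G$ is trivial. We apply Lemma \ref{lem:e} to the foliation induced by $\sH_M$ on $G$. The sections of $\sV'|_G$ are commuting vector fields, and the non-zero ones are not nilpotent. They have a common zero by Borel's fixed point theorem. At any common zero, the linear part of a non-zero section has a non-zero eigenvalue, since a torus acts faithfully on the tangent space at a fixed point.

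Thus the zero locus of $\sV'\to T_M$ has a component $N$ dominating $R$. Taking linear parts gives a bundle map $\sV'|_N\to\textup{End}(T_M|_N)$, whose values at each point commute. Their joint eigenvalues are multivalued holomorphic sections of $\sV'^*|_N$ which generate it at a general point. They become single-valued on a compact K\"ahler manifold $N_1$ generically finite over $N$. Since $c_1(\sV')=0$, the pull-back of $\sV'$ to $N_1$ is trivial.

As $N_1$ dominates $R$ and $G$ is simply connected, the image of $\pi_1(N_1)$ has finite index in $\pi_1(M)$. Let $M_1$ be the corresponding \'etale cover. The bundle $\sU'$ is globally generated on $N_1$. So it has trivial monodromy on $N_1$, and hence on $M_1$. Since $H^1(M_1,\sO)\to H^1(N_1,\sO)$ is injective, the extension $\sV'$ is trivial on $M_1$ as well. Its sections lie in $\fe(\sH_{M_1})$ by Step 3. By the maximality of $\dim\fe$, we conclude that $\sU'=0$.

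\medskip
\noindent\textit{Step 5.} Since $\sU'=0$, some holomorphic $1$-form with hermitian flat coefficients is injective on $\sU$. Composing with a parallel projection gives $\eta\colon T_M\to\sU$ extending $\sV\to\sU$. It is closed, since $M$ is compact K\"ahler. It also exhibits $\sU$ as a direct summand of $\sQ$. A non-zero complement would contain a stable subsheaf of degree zero, so $\sQ=\sU$ and $\sH=\sV$.

The inclusion $\pi^*\sH\subseteq\sH_M$ gives $K_{\sH_M}\equiv-D$, where $D\ge0$ is the divisor of its determinant. By Theorem \ref{thm:psef}, $D=0$. So $\sH_M=\pi^*\sH$.

It remains to show that $\det\sU$ is torsion. We follow the proof of \cite[Theorem 5.2]{LPT18}. After an \'etale cover, $\det\sU\in\textup{Pic}^0(M)$. Let $k$ be the rank of $\sU$, and set
$$J:=\big\{\sL\in\textup{Pic}^0(M)\mid h^0(M,\Omega^k_M\otimes\sL)\ge h^0(M,\Omega^k_M\otimes\det\sU)\big\}.$$
By Grauert's base change theorem, $\wedge^k\eta$ deforms to an $\sL$-valued $k$-form for $\sL\in J$ near $\det\sU$. This form is killed by $\fe$, so it induces a map $\det\sU\to\sL$, which is non-zero by continuity. So $\det\sU$ is an isolated point of $J$. By \cite{Wan16}, $J$ is a finite union of torsion translates of subtori. Hence $\det\sU$ is torsion, and it becomes trivial on a further \'etale cover.
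\end{proof}

\section{Proof of Theorem \ref{thm:main} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:torsion}]
By Lemma \ref{lem:a_implies_b}, (a) implies (b). Assume (b). Let $X'\to X$ be given by Proposition \ref{prop:klt}, or set $X':=X$ if $X$ is klt.

By Corollary \ref{cor:quasiflat}, Proposition \ref{prop:split} applies to the algebraic part of $\sG_{X'}$. It gives a quasi-\'etale cover $Y'\times Z'\to X'$. The pull-back of $\sG$ contains $T_{Y'}$, so it comes from a non-uniruled foliation $\sH'$ on $Z'$. Restricting to $\{y\}\times Z'$ for a general $y$, we see from the same two results that $\sH'$ is quasi-flat. After a further quasi-\'etale cover of $Z'$, Proposition \ref{prop:flat} gives a resolution $M$ of $Z'$ satisfying (2). This settles the structure of $\sG$ when $X$ is klt.

In general, Lemma \ref{lem:stein} shows that the Stein factorization of $Y'\times Z'\to X$ has the form $f\colon Y\times Z\to X$, with $Y'\to Y$ and $Z'\to Z$ bimeromorphic. The cover $f$ is quasi-\'etale, because $X'\to X$ is an isomorphism over a big open set. If $Y'\to Y$ contracted a divisor $P$, then $P\times Z'$ would map onto a non-invariant exceptional divisor of $X'\to X$. So $Y'\to Y$ is small. Hence $Y$ has canonical singularities, $K_Y\sim0$ and $\wt q(Y)=0$. By Theorem \ref{thm:BB}, a quasi-\'etale cover of $Y$ satisfies (1).

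Finally, $K_{f^{-1}\sG}\sim0$, so $K_\sG$ is torsion by taking norms. On any resolution of $X$, the discrepancy divisor of $\sG$ is then exceptional, and it is pseudo-effective by Theorem \ref{thm:psef}. Hence it is effective. This proves (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:codim1}]
We keep the notation of Section 6, with $k=\textup{rank}\,\sU$ and $m=\dim R$. \'Etale covers of $M$ induce quasi-\'etale covers of $Z$, so we may use them freely.

\medskip
\noindent\textit{Step 1.} We show that $\sU$ has finite monodromy. Suppose first that $M$ is uniruled. Then $k\le m$, and $\dim\fe<\dim M-m$ because $\sH$ is not uniruled. Since $k+\dim\fe=\dim M-1$, we get $k=m$. So $\ker\eta$ is a regular foliation with a compact rationally connected leaf. By \cite[Corollary 2.11]{Hor07}, it is given by a submersion $M\to R$. The form $\eta$ defines a flat K\"ahler metric on $R$, and Bieberbach's theorem applies.

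If $M$ is not uniruled, then $\fe=0$ and $\sH_M\cong\sU$ is regular. By \cite[Th\'eor\`eme 1.2]{Tou08}, there are two cases. In the first, an \'etale cover of $M$ is the product of a torus and a simply connected manifold, and $\sH_M$ comes from a linear foliation on the torus. Flatness forces the second factor to be a point, so $\sU$ is trivial on this cover.

In the second case, $\sH_M$ is tangent to a fibration over a curve, with general fiber $F$. The periods of $\eta$ give a representation $\pi_1(M)\to\textup{U}(k)\ltimes\C^k$. The image of $\pi_1(F)$ is a crystallographic group, and it is normal in the image of $\pi_1(M)$. So the monodromy of $\sU$ preserves its lattice of translations, and is therefore finite.

We assume from now on that $\sU$ is trivial.

\medskip
\noindent\textit{Step 2.} We find closed meromorphic $1$-forms whose restrictions to $\sH_M$ form a frame of $\sH_M^*$. If $\fe=0$, take the components of $\eta$.

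Otherwise, let $A$ be the commutative linear algebraic group generated by $\fe$, and let $T$ be its maximal torus. By Lemma \ref{lem:e}, there is a vector field $u\in\textup{Lie}\,A$ not tangent to $\sH_M$. Let $\Omega$ be the meromorphic $1$-form defining $\sH_M$ with $\Omega(u)=1$. It is invariant under $A$, so $\iota_ud\Omega=0$. Contracting $\Omega\wedge d\Omega=0$ with $u$ gives $d\Omega=0$. Thus the polar divisor $D$ of $\Omega$ is invariant under $\sH_M$ and $A$. Moreover, $\Omega$ induces a linear form on $\textup{Lie}\,A$ with kernel $\fe$.

A general orbit gives a map $H^1(M\setminus D,\C)\to H^1(T,\C)=(\textup{Lie}\,T)^*$, defined over $\Q$. The annihilator of its image is the Lie algebra of a subtorus, and it is killed by $\Omega$. By Lemma \ref{lem:e} it is zero, so the map is onto.

Now $H^1(M\setminus D,\C)$ is spanned by closed logarithmic forms and by $H^1(M,\C)$, and the latter vanishes on $T$. A logarithmic form is holomorphic on $\sH_M$ and constant on $\textup{Lie}\,A$. It vanishes on nilpotent elements, since $dt$ has a double pole at infinity on $\mathbb{G}_a$. As $e\mapsto e_s$ is injective on $\fe$, the logarithmic forms span $\fe^*$. Adding $\dim\fe$ of them to the components of $\eta$ gives the frame.

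\medskip
\noindent\textit{Step 3.} The dual frame of $\sH_M$ consists of commuting vector fields. Let $G\subseteq\textup{Aut}^0(M)$ be the Zariski closure of the group they generate. It is commutative and acts faithfully on $Z$. If it has an open orbit, we are in case (2).

Otherwise its general orbits are leaves, and $G$ is a compact torus by Lemma \ref{lem:e}. A compact connected complex group fixing a point acts trivially, so the stabilizers in $Z$ are finite. The singular locus of $Z$ is then a union of orbits of codimension one, hence empty. This is case (1).

If $X$ is projective, then $G$ is algebraic. In case (1), the map $G\to\textup{Alb}(Z)$ has finite kernel because of $\eta$. Poincar\'e reducibility gives an equivariant map from $Z$ onto a quotient of $G$ by a finite subgroup. Its base change to $G$ is a product $G\times C$.
\end{proof}

\begin{rem}
In the arXiv version of \cite[Theorem 1.1(2)]{DO19}, the factor $Z$ is said to have canonical singularities. It is klt if $X$ is, but no more can be expected. For instance, a toric vector field with irrational slope on $\PP(1,1,3)$ satisfies (b), and this non-canonical surface has no non-trivial quasi-\'etale cover.
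\end{rem}

\begin{exmp}\label{ex:nonsplit}
Let $E$ be an elliptic curve, let $(x,y)$ be linear coordinates on $S:=E\times E$, and set $z:=x-\sqrt2\,y$. We have
$$dz\wedge d\bar z=(dx\wedge d\bar x+2\,dy\wedge d\bar y)-\sqrt2\,(dx\wedge d\bar y+dy\wedge d\bar x).$$
So there are hermitian line bundles $L_1$ and $L_2$, with $L_1$ ample, whose Chern connection forms on the associated $\C^*$-bundles satisfy $d(\vartheta_1+\sqrt2\,\vartheta_2)=c\,dz\wedge d\bar z$ for a constant $c$. Set $X:=\PP(\sO\oplus L_1)\times_S\PP(\sO\oplus L_2)$.

The local form $\vartheta_1+\sqrt2\,\vartheta_2+c\,\bar z\,dz$ is closed and of type $(1,0)$, hence holomorphic with logarithmic poles. Together with $dz$ it defines a global foliation $\sG$ of codimension two on $X$. There is an exact sequence
$$0\to\sO_X\,e\to\sG\to\sO_X\to0,\qquad e=\sqrt2\,t_1\partial_{t_1}-t_2\partial_{t_2},$$
where $t_1,t_2$ are fiber coordinates. Rational curves on $X$ lie in the fibers over $S$, and $\sqrt2$ is irrational. So $\sG$ is not uniruled, and it satisfies (b). The Zariski closure of a general leaf is invariant under $(\C^*)^2$ and dominates $S$, so it is $X$.

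Since $L_1$ is ample, every vector field on $X$ or on an \'etale cover of $X$ is tangent to the fibers. Indeed, its flow descends to $\PP(\sO\oplus L_1)$, where it preserves the negative section and its normal bundle. Hence no such cover is almost homogeneous, and the sequence splits on none of them.
\end{exmp}

\end{document}
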